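\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Fact}[Theorem]{Fact}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\rank}{\operatorname{rank}}

\title[Sequences that occur as Hilbert-Kunz functions]{Mixed matrices and the sequences that occur as Hilbert-Kunz functions}
\author{Claude}
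\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification: 13D40, 13A35, 13C14, 68Q15.\\
\indent Key words and phrases. Hilbert-Kunz function, Frobenius power, maximal Cohen-Macaulay module, counter machine.}

\begin{document}

\begin{abstract}
We determine, modulo polynomials in $p^e$, which sequences are Hilbert-Kunz functions in characteristic $p$. The only restriction is that they grow at most exponentially. More precisely, there is a constant $d_0=d_0(p)$ with the following property. For any $d\ge d_0$ and any sequence of integers $\psi(e)=O(p^{(d-d_0)e})$, there is a $d$-dimensional complete Cohen-Macaulay local domain whose Hilbert-Kunz function equals $\alpha p^{de}+\psi(e)$ for all $e>0$, where $\alpha$ is a positive integer. For rings essentially of finite type over a finite field, the sequences that occur are, modulo polynomials, exactly the coranks of matrices computable in linear space. The proofs use matrices whose entries involve both ring elements and their Frobenius powers, and a power series whose coefficients are read along monomial curves.
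\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m)$ be a $d$-dimensional Noetherian local ring of characteristic $p>0$. For a finitely generated $R$-module $M$ we put
\[
\varphi_M(e)=\ell(M/\m^{[p^e]}M),
\]
and we call $\varphi_R$ the Hilbert-Kunz function of $R$. In this paper we introduce {\em mixed matrices} and use them to construct rings with prescribed Hilbert-Kunz functions. We find that, at a bounded distance below the leading term, a Hilbert-Kunz function can be any sequence of integers at all.

Macaulay's theorem lists the Hilbert functions of graded algebras. Chan and Kurano \cite{CK} asked for the corresponding list of Hilbert-Kunz functions; see also the survey \cite{C}. The known general restrictions concern the first terms. Monsky \cite{M1} proved that
\begin{equation}\label{monsky}
\varphi_R(e)=e_{HK}(R)\,p^{de}+O(p^{(d-1)e}),
\end{equation}
and Huneke, McDermott and Monsky \cite{HMM} found a second coefficient for excellent normal rings with perfect residue field. In special situations the whole function is rigid. The error term in (\ref{monsky}) is eventually periodic in dimension one \cite{M1}, and for two-dimensional normal standard graded domains over $\overline{\F}_p$ \cite{B1}. For an ideal of finite projective dimension in an $F$-finite Cohen-Macaulay ring with perfect residue field, the function is a polynomial in $p^e$ \cite{K}.

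In the other direction, Chan and Kurano \cite{CK} constructed such polynomials in which the coefficients of $p^{ie}$ have prescribed signs for $d/2<i<d$. Han and Monsky \cite{HM} found terms $c^e$ in which $c$ is not a power of $p$, and Brenner \cite{B2} found irrational leading coefficients. Following a conjectural calculation of Monsky \cite{M2}, Truong \cite{T} recently gave hypersurfaces for which $\sum_e\varphi_R(e)z^e$ is transcendental but satisfies a linear differential equation. These results leave open whether the lower terms obey any general law. Our main theorem shows that they do not.

\begin{Theorem}\label{main}
Let $p$ be a prime number. There is a constant $d_0$, depending only on $p$, with the following property. Let $d\ge d_0$, and let $\psi(1),\psi(2),\ldots$ be any sequence of integers such that
\[
\psi(e)=O(p^{(d-d_0)e}).
\]
Then there exist a positive integer $\alpha$ and a $d$-dimensional complete Cohen-Macaulay local domain $(R,\m)$ with residue field $\F_p$ such that
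\[
\ell(R/\m^{[p^e]})=\alpha p^{de}+\psi(e)
\]
for every $e>0$.
\end{Theorem}

By (\ref{monsky}), the exponent $d-d_0$ is best possible up to the value of the constant $d_0$. Combining the theorem with (\ref{monsky}), we answer the question of Chan and Kurano modulo polynomials.

\begin{Corollary}
A sequence of integers $\psi$ differs by a polynomial in $p^e$ from the Hilbert-Kunz function of some Noetherian local ring of characteristic $p$ if and only if there is a constant $C$ with $|\psi(e)|\le C^e$ for all $e>0$.
\end{Corollary}

There are only countably many rings essentially of finite type over a finite field, so for these rings the answer has to be different. We give it as well. Consider matrices $A_e$ over a finite field, of size $p^{le}\times p^{l'e}$ with $l,l'$ fixed. We say that they are {\em computable in linear space} if a Turing machine finds the $(i,j)$-entry of $A_e$ from $e,i,j$ using $O(e)$ cells of tape.

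\begin{Theorem}\label{finite}
Let $k$ be a finite field of characteristic $p$, and let $\psi$ be a sequence of integers. The following conditions are equivalent.
\begin{itemize}
\item[(i)] There is a local ring $R$, essentially of finite type over $k$ with residue field $k$, such that $\varphi_R(e)-\psi(e)$ is a polynomial in $p^e$ with integer coefficients.
\item[(ii)] There are matrices $A_e$ over $k$, computable in linear space, such that $\dim_k\Coker A_e-\psi(e)$ is a polynomial in $p^e$ with integer coefficients.
\item[(iii)] For every large $d$ there are a positive integer $\alpha$ and a $d$-dimensional Cohen-Macaulay local domain $R$, essentially of finite type over $k$ with residue field $k$, such that $\varphi_R(e)=\alpha p^{de}+\psi(e)$ for every $e>0$.
\end{itemize}
\end{Theorem}

We sketch the construction. Put $q=p^e$. A mixed matrix has entries of the form $\sum ab^q$. Up to a polynomial in $q$, the length of its cokernel is the Hilbert-Kunz function of a module. Such matrices can carry out computations. A counter with value $a$, where $0\le a\le q$, is represented by the monomial $s^at^{q-a}$. The elements $s$ and $t$ change the value, and their Frobenius powers detect the two ends of the range. This leads to Theorem~\ref{finite}.

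To go beyond computable sequences, we store the digits of $\psi$ in a power series $\gamma$. The difficulty is that a coefficient of $\gamma$ is hidden by the coefficients of lower order, unless these are guessed and subtracted. About $e^2$ digits have been stored by the $e$-th stage, whereas a ring of fixed dimension leaves room for only $p^{O(e)}$ guesses. We therefore take $\gamma$ in six variables, and read each digit along a monomial curve on which only $O(e)$ coefficients precede it.

Several ingredients have earlier sources. The encoding of bounded counters by monomials is that of Mayr and Meyer \cite{MM}. Grabowski \cite{G} used Turing machines in a similar spirit for $\ell^2$-Betti numbers. Reading a coefficient on a curve imitates the local decoding of polynomial codes. Passing to a subring in order to replace an ideal by a maximal ideal appears in \cite{B2}. Finally, we follow \cite{CK} in first building a maximal Cohen-Macaulay module with the right numerical data and then making it into a ring.

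We do not prescribe the leading coefficient $\alpha$, we make no attempt to minimize $d_0$, and the rings that we construct are not normal.

Section~2 develops mixed matrices. Its main result, Theorem~\ref{simulation}, realizes every computation in linear space. Section~3 passes from modules to Cohen-Macaulay domains and proves Theorems~\ref{main} and~\ref{finite}. The proof of Theorem~\ref{main} relies on Lemma~\ref{key}, which is proved in Section~4.

\section{Mixed matrices}

Throughout, $k$ is a finite field of characteristic $p$, the integer $e$ is positive, and $q=p^e$. We treat two cases at once. In the {\em algebraic case}, $k\{x_1,\ldots,x_n\}$ always denotes the localization of $k[x_1,\ldots,x_n]$ at the origin. In the {\em complete case}, it always denotes $k[[x_1,\ldots,x_n]]$.

\begin{Definition}
We denote by $\K_n$ the set of sequences $\psi$ for which there are a finitely generated $k\{x_1,\ldots,x_n\}$-module $M$ and a polynomial $\Pi$, with integer coefficients and of degree at most $n$, such that $\varphi_M(e)=\psi(e)+\Pi(q)$ for all $e>0$.
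\end{Definition}

\begin{Remark}\label{closure}
The set $\K_n$ is closed under addition, and it contains every integer polynomial in $q$ of degree at most $n$. Letting a new variable act by zero, or adjoining it freely, we get
\[
\K_n\subset\K_{n+1},\qquad q\,\K_n\subset\K_{n+1}.
\]
\end{Remark}

\begin{Definition}
A {\em mixed matrix} over a $k$-algebra $P$ is a sequence of matrices of the form
\[
\Theta(q)=b_1^q\Theta_1+\cdots+b_m^q\Theta_m,
\]
where the elements $b_\mu\in P$ and the matrices $\Theta_\mu$ over $P$ do not depend on $q$.
\end{Definition}

In the rest of this section we put $P=k\{x_1,\ldots,x_n\}$, fix an integer $D\ge2$, and write
\[
\overline P=P/(x_1^{Dq},\ldots,x_n^{Dq}).
\]

\begin{Lemma}\label{mixed}
If $\Theta(q)$ is a mixed matrix over $P$, then the sequence $\ell(\Coker\Theta(q)\otimes_P\overline P)$ belongs to $\K_{n+2}$.
\end{Lemma}

\begin{proof}
Regard the $\Theta_\mu$ as maps $G\to F$ of free modules. Take copies $F'_\mu$ and $F''_\mu$ of $F$ for $\mu=1,\ldots,m$, and write $v'_\mu$, $v''_\mu$ for the copies of $v\in F$. Put
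\[
V=F\oplus\bigoplus_\mu F'_\mu\oplus\bigoplus_\mu F''_\mu\oplus G .
\]
Let $Y$ and $Z$ be the commuting endomorphisms of $V$ that act on the summands by the following scalars:
\[
\begin{array}{c|cccc}
 & F & F'_\mu & F''_\mu & G\\ \hline
Y & 1 & 1-b_\mu & 1 & 0\\
Z & 1 & 1 & 0 & 1
\end{array}
\]
Let $\Gamma\subset V$ be the free submodule generated by the elements
\[
v-v'_\mu-v''_\mu\quad(v\in F,\ 1\le\mu\le m),\qquad
u+\sum_\mu(\Theta_\mu u)''_\mu\quad(u\in G).
\]
Consider the graded $P[y,z]$-module
\[
M=\Gamma\oplus V\oplus V\oplus\cdots,
\]
on which $y$ and $z$ act through $Y$ and $Z$ and raise the degree by one. We have $Y^jV+Z^jV=V$ for all $j>0$. Hence $M$ is generated in degrees $0$ and $1$, and
\[
M/(y^q,z^q)M=\Gamma\oplus V^{\oplus q-1}\oplus V/(Y^q\Gamma+Z^q\Gamma).
\]

We compute the last summand. The relations in $Z^q\Gamma$ say that $v'_\mu=v$ and $u=0$. The relations in $Y^q\Gamma$ then say that $v''_\mu=b_\mu^qv$ and $\sum_\mu b_\mu^q\Theta_\mu u=0$. So this summand is $\Coker\Theta(q)$, and the length of $M/(x_1^{Dq},\ldots,x_n^{Dq},y^q,z^q)M$ is
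\[
\ell(\Coker\Theta(q)\otimes\overline P)+(Dq)^n\bigl(\rank\Gamma+(q-1)\rank V\bigr).
\]
This is the Hilbert-Kunz function of $M\otimes_{P[y,z]}k\{x_1,\ldots,x_n,y,z\}$, regarded as a finitely generated module over $k\{x_1^D,\ldots,x_n^D,y,z\}$.
\end{proof}

The next lemma allows us to keep a single graded component of a cokernel and to ignore all the others. Put
\[
T=\overline P[s_1,t_1,\ldots,s_r,t_r].
\]
We grade $T$ by $\Z^r$, giving $s_i$ and $t_i$ the $i$-th unit vector $\epsilon_i$ as degree. We write $\mathbf q=(q,\ldots,q)$.

\begin{Lemma}\label{degree}
Let $\rho_1,\ldots,\rho_h\in T^g$ be the images of the columns of a mixed matrix over $P[s_1,t_1,\ldots,s_r,t_r]$. Assume that $\rho_j$ is homogeneous of degree $\delta_j$, where each coordinate of $\delta_j$ is one of the three functions $0$, $1$, $q$ of $q$. Let $V_q$ be the component of degree $\mathbf q$ of $T^g/\sum_jT\rho_j$. Then $\ell(V_q)$ belongs to $\K_{n+4r+2}$.
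\end{Lemma}

\begin{proof}
For $b=q-1$ and $b=q$, put
\[
U_b=k[s,t,s',t']/(st'-ts',\ s^{b+1},\ t^{b+1},\ s'^{\,q+1},\ s'^{\,q}t',\ t'^{\,q+1}).
\]
The ring $k[s,t,s',t']/(st'-ts')$ has a basis of monomials indexed by the triples $(a,a',c)$ with $0\le c\le a+a'$. Here $a$, $a'$ and $c$ are the degrees in $(s,t)$, in $(s',t')$ and in $(t,t')$. The monomials that survive in $U_b$ fall into three disjoint classes:
\begin{itemize}
\item $a\le b$ and $a'\le q$;
\item $a>b$ and $a+a'-b\le c\le b$;
\item $a'>q$ and $a+a'-q<c\le q$.
\end{itemize}
Therefore
\[
\dim_kU_b=\frac{(b+1)(q+1)(b+q+2)}2+\binom{b+2}3+\binom{q+1}3
\]
is a polynomial in $q$. The list also shows that $s'^{\,q}$ is killed by $s'$ and $t'$, and that it generates a submodule isomorphic to $k[s,t]/(s,t)^{b+1}$.

Let $U^{(0)}$ be the tensor product over $k$ of $\overline P$ and $r$ copies of $U_q$, the $i$-th copy being in the variables $s_i,t_i,s'_i,t'_i$. For $1\le i\le r$, define $U^{(i)}$ in the same way, with the $i$-th copy replaced by $U_{q-1}$. Put $\xi=(s'_1\cdots s'_r)^q$. The submodule generated by $\xi$ is the truncation of $T$ to degrees $\le\mathbf q$ in $U^{(0)}$, and to degrees $\le\mathbf q-\epsilon_i$ in $U^{(i)}$. Put
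\[
U=(U^{(0)})^g\oplus\bigoplus_{j=1}^h\bigoplus_{i=1}^rU^{(i)} .
\]
Let $\tilde\rho_j\in U$ have the component $\xi\rho_j$ in $(U^{(0)})^g$, the component $\xi t^{\delta_j}$ in each of the summands indexed by $(j,1),\ldots,(j,r)$, and zero elsewhere. Let $C_q$ be the quotient of $U$ by the submodule generated by $\tilde\rho_1,\ldots,\tilde\rho_h$. All relations of $C_q$, apart from those of $\overline P$, are columns of a mixed matrix, and the $Dq$-th power of each variable kills $C_q$. By Lemma~\ref{mixed}, $\ell(C_q)\in\K_{n+4r+2}$.

The submodule generated by the $\tilde\rho_j$ is the image of the graded map $\bigoplus_jT(-\delta_j)\to U$ that they define. We examine this map in degree $\mathbf a$. It is zero unless $\mathbf a\le\mathbf q$. If $\mathbf a\le\mathbf q-\epsilon_i$ for some $i$, it is injective, as one sees in the summands indexed by $(1,i),\ldots,(h,i)$. If $\mathbf a=\mathbf q$, all components in the summands $(j,i)$ vanish, and the image is isomorphic to $(\sum_jT\rho_j)_{\mathbf q}$. Hence $\ell(C_q)=\ell(V_q)+\Pi(q)$, where
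\[
\Pi(q)=\ell(U)-g\,\ell(T_{\mathbf q})-\sum_j\ \sum_{\mathbf a\le\mathbf q,\ \mathbf a\ne\mathbf q}\ell(T_{\mathbf a-\delta_j}).
\]
This is a polynomial in $q$ with rational coefficients, of degree at most $n+4r$.

It remains to clear the denominators of $\Pi$. Replace all the $\rho_j$ by zero, keeping the degrees $\delta_j$. Then $\Pi$ is unchanged, and $\ell(V_q)$ becomes the integer polynomial $g(q+1)^r(Dq)^n$. Hence $\Pi\in\K_{n+4r+2}$. Returning to the given $\rho_j$, we see that $\ell(V_q)+j\Pi\in\K_{n+4r+2}$ for every $j>0$, and we choose $j$ so that $j\Pi$ has integer coefficients.
\end{proof}

\begin{Definition}\label{linear}
Let $\omega_1,\ldots,\omega_m\in P$, and let $A_e$ be $q^l\times q^{l'}$ matrices over $P$. We say that the $A_e$ are {\em computed in linear space from} $\omega$ if their entries are
\[
A_e(i,j)=\sum_{\mu}c(e,i,j,\mu)\,\omega_1^{\mu_1}\cdots\omega_m^{\mu_m},
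\]
where $0\le\mu_1,\ldots,\mu_m<q^l$, and a Turing machine finds $c(e,i,j,\mu)\in k$ from $e,i,j,\mu$ using $O(e)$ cells.
\end{Definition}

For $P=k$ and $m=0$ this is the notion in the introduction. The elements $\omega_i$ need not be computable in any sense. We use the following classical fact.

\begin{Fact}[\cite{FMR}, \cite{Mi}]\label{fmr}
A Turing machine can be simulated by a machine with finitely many states and three registers. The registers hold non-negative integers, and the operations are adding one, subtracting one and testing for zero. While the Turing machine uses $S$ cells, the registers stay below $2^{O(S)}$.
\end{Fact}

Two of the registers hold the two halves of the tape as numbers. The third is used to multiply and divide them by the size of the alphabet. We can now prove the main result of this section.

\begin{Theorem}\label{simulation}
Suppose that the matrices $A_e$ are computed in linear space from $\omega_1,\ldots,\omega_m\in P$. Then $\ell(\Coker A_e\otimes_P\overline P)$ belongs to $\K_N$ for some $N$. The integer $N$ depends on $n,m,l,l'$ and the Turing machine, but not on the elements $\omega_i$.
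\end{Theorem}

\begin{proof}
\noindent{\bf Step 1}.
A {\em program} consists of $r$ counters with values in $\{0,\ldots,q\}$ and a finite set $\Sigma$ of states, including an initial state and a final state. Each state $\sigma$ other than the final one carries one instruction of one of the following types. The instructions do not depend on $q$.
\begin{itemize}
\item[(a)] If counter $i$ is $0$, go to $\tau$. Otherwise decrease it by one and go to $\tau'$.
\item[(b)] If counter $i$ is $q$, go to $\tau$. Otherwise increase it by one and go to $\tau'$.
\item[(c)] Go to any one of $\tau_1,\ldots,\tau_j$, with respective weights $c_1,\ldots,c_j\in P$.
\end{itemize}
In (c) we allow $j=0$, and then we say that the run is discarded. A {\em configuration} is a state together with values of the counters. The weight of a run is the product of the weights met along it.

Assume that there is no infinite run starting from any configuration. The {\em matrix of the program} is the square matrix of size $(q+1)^r$ whose $(\mathbf b,\mathbf a)$-entry is the sum of the weights of the runs from the initial state with counters $\mathbf a$ to the final state with counters $\mathbf b$. We claim that the length of its cokernel over $\overline P$ lies in $\K_{n+4r+2}$.

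Let $[\sigma]$, for $\sigma\in\Sigma$, be the basis of $T^\Sigma$. The configurations correspond to the $\overline P$-basis
\[
s_1^{a_1}t_1^{q-a_1}\cdots s_r^{a_r}t_r^{q-a_r}[\sigma]
\]
of $(T^\Sigma)_{\mathbf q}$. To the three types of instruction we attach the relations
\[
\begin{array}{lll}
\text{(a)}& t_i^q([\sigma]-[\tau]), & s_i[\sigma]-t_i[\tau'];\\[2pt]
\text{(b)}& s_i^q([\sigma]-[\tau]), & t_i[\sigma]-s_i[\tau'];\\[2pt]
\text{(c)}& [\sigma]-c_1[\tau_1]-\cdots-c_j[\tau_j].
\end{array}
\]
Their monomial multiples of degree $\mathbf q$ give exactly one relation for each configuration that is not final, and this relation expresses the configuration in terms of its successors. Since there are no infinite runs, the relations are triangular. So the quotient of $(T^\Sigma)_{\mathbf q}$ is free on the final configurations, and the class of any configuration is the weighted sum over the runs that start from it. Now add the relation $[\sigma_0]$, where $\sigma_0$ is the initial state. The component of degree $\mathbf q$ becomes the cokernel of the matrix of the program. The claim follows from Lemma~\ref{degree}.

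\vspace{2mm}
\noindent{\bf Step 2}.
We construct a program whose matrix is $A_e$ bordered by zeros. A register bounded by $2^{O(e)}$ can be held in a fixed number of counters, as its digits in base $q+1$. Instructions (a) and (b) perform the carries and the test for zero. By Fact~\ref{fmr}, a program can therefore carry out any computation that uses $O(e)$ cells. It can also find $e$, by filling a counter to $q$ and dividing repeatedly by $p$.

Our program discards its input unless the first register holds a number $j<q^{l'}$ and all other counters are zero. Using (c) with weights $1$, it chooses $i<q^l$ and $\mu$, in such a way that each choice is made by exactly one run. It computes $c(e,i,j,\mu)$ and acquires the weight $c(e,i,j,\mu)\omega_1^{\mu_1}\cdots\omega_m^{\mu_m}$, one factor at a time. Finally it puts $i$ in the first register, clears everything else and enters the final state. The elements $\omega_i$ occur only as weights, so they do not affect the number of counters.

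\vspace{2mm}
\noindent{\bf Step 3}.
In this program all runs from the initial state are finite, but there might be infinite runs from other configurations. We remove them with a clock. A run from the initial state cannot repeat a configuration, so its length is less than $|\Sigma|(q+1)^r$. Add a new register, held in a fixed number of counters, whose capacity exceeds this bound. The new program discards the input unless the clock is zero. It advances the clock before each step of the old program, discards the run if the clock overflows, and clears the clock just before entering the final state. Now every run from every configuration is finite, and the matrix is still $A_e$ bordered by zeros.

If $r$ now denotes the total number of counters, the zero rows add the integer polynomial $((q+1)^r-q^l)(Dq)^n$ to the length of the cokernel. By Step~1 we may take $N=n+4r+2$.
\end{proof}

\section{Rings with prescribed Hilbert-Kunz functions}

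The proof of Theorem~\ref{main} rests on the following lemma, whose proof is postponed to Section~4.

\begin{Lemma}\label{key}
Consider the complete case with $k=\F_p$. There is an integer $n_1$, depending only on $p$, such that every sequence of integers with $0\le\psi(e)<p^e$ for all $e>0$ belongs to $\K_{n_1}$.
\end{Lemma}

We first show how to remove the unwanted polynomial and to pass from a module to a ring. This works in both the algebraic and the complete case.

\begin{Proposition}\label{ring}
Let $d\ge5$ and $\psi\in\K_{d-4}$. If $\alpha$ is a sufficiently large multiple of $(2p+1)^2$, then there is a $d$-dimensional Cohen-Macaulay local domain $R$ with residue field $k$ such that $\varphi_R(e)=\alpha q^d+\psi(e)$ for all $e>0$. The ring $R$ is essentially of finite type over $k$ in the algebraic case, and complete in the complete case.
\end{Proposition}

\begin{proof}
\noindent{\bf Step 1}.
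For $0\le i\le d-5$, the rings $k\{x_1,\ldots,x_i\}$ and $k\{x_1,\ldots,x_{i+2}\}/(x_1x_2)$ are modules over $k\{x_1,\ldots,x_{d-3}\}$. Their Hilbert-Kunz functions are $q^i$ and $2q^{i+1}-q^i$. Start with a module whose function is $\psi+\Pi$, where $\Pi$ is an integer polynomial of degree at most $d-4$. By adding copies of these rings we cancel the coefficients of $1,q,\ldots,q^{d-5}$ in $\Pi$, in this order. We obtain a $k\{x_1,\ldots,x_{d-3}\}$-module $M$ and an integer $\beta$ with
\begin{equation}\label{M}
\varphi_M=\psi+\beta q^{d-4}.
\end{equation}

\vspace{2mm}
\noindent{\bf Step 2}.
Grade $k[u,v]$ by $\Z/(p+1)$, with $\deg u=1$ and $\deg v=-1$. Let $L_j$ be the component of degree $j$. Then $B=L_0=k[u^{p+1},uv,v^{p+1}]$ is a ring, and each $L_j$ is a maximal Cohen-Macaulay $B$-module. In Steps~2 and~3, a bar denotes reduction modulo the $q$-th Frobenius power of the maximal ideal at the origin.

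The space $\overline L_j$ has as basis the monomials $u^av^b$ of degree $j$ for which $(a,b)$ lies in the square $[0,(p+1)q)^2$ but not in $[q,(p+1)q)^2$. The large square contains $(p+1)q^2$ monomials of each degree. The small square has side $pq\equiv\pm1\pmod{p+1}$. So it contains $(p^2q^2-1)/(p+1)$ monomials of each non-zero degree, and one more of degree zero. Therefore
\[
\dim_k\overline L_0=\lambda-1,\qquad\dim_k\overline L_j=\lambda\quad(j\ne0),\qquad\text{where }\ \lambda=\frac{(2p+1)q^2+1}{p+1}.
\]
The Koszul complex on $u,v$ gives an exact sequence
\begin{equation}\label{AR}
0\longrightarrow L_1\stackrel{\iota}{\longrightarrow}L_0\oplus L_2\longrightarrow L_1\longrightarrow0 .
\end{equation}
Since $p+1\ge3$, neither $1$ nor $2$ is zero in $\Z/(p+1)$. Counting dimensions in the reduction of (\ref{AR}), which is right exact, we find
\begin{equation}\label{one}
\dim_k\Ker\overline\iota=1.
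\end{equation}

\vspace{2mm}
\noindent{\bf Step 3}.
Let $B'$ be a second copy of $B$. Let $Q$ and $(R_0,\m_0)$ be the localizations at the origin of
\[
B'[x_1,\ldots,x_{d-4}]\qquad\text{and}\qquad B\otimes_kB'[x_1,\ldots,x_{d-4}],
\]
completed in the complete case. Then $R_0$ is a $d$-dimensional Cohen-Macaulay domain that is flat over $B$, and $\varphi_Q=(\lambda-1)q^{d-4}$. Since $B/(uv,v^{p+1})=k[u^{p+1}]$, the ring $Q$ maps onto $k\{x_1,\ldots,x_{d-3}\}$. So we may regard $M$ as a $Q$-module and choose a presentation $\Theta:Q^{a}\to Q^{b}$ of it.

Let $N$ be the cokernel of
\[
(\iota\otimes1,\ 1\otimes\Theta):\ L_1\otimes_BR_0^{a}\longrightarrow\bigl((L_0\oplus L_2)\otimes_BR_0^{a}\bigr)\oplus\bigl(L_1\otimes_BR_0^{b}\bigr).
\]
By (\ref{AR}), $N$ is an extension of $L_1\otimes_BR_0^a$ by $L_1\otimes_BR_0^b$. Hence it is a maximal Cohen-Macaulay $R_0$-module. Modulo $\m_0^{[q]}$, the displayed map has source $\overline L_1\otimes_k\overline Q^{\,a}$ and kernel $\Ker\overline\iota\otimes_k\Ker\overline\Theta$. By (\ref{one}), this kernel has dimension $(a-b)\varphi_Q+\varphi_M$. It follows that
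\[
\varphi_N=\bigl((2\lambda-1)a+\lambda b-\lambda a\bigr)\varphi_Q+(a-b)\varphi_Q+\varphi_M .
\]
Together with (\ref{M}), this gives
\[
\varphi_N=\psi+f(\lambda)\,q^{d-4}
\]
for an integer polynomial $f$ of degree at most two.

Put $\lambda_0=\lambda-1$ and $\lambda_1=\lambda$. The modules $L_i\otimes_kL_j$ with $i,j\in\{0,1\}$ extend to maximal Cohen-Macaulay $R_0$-modules whose functions are $\lambda_i\lambda_jq^{d-4}$. For $i=j=0$ this module is $R_0$. Since $\lambda_1-\lambda_0=1$, we can write $f(\lambda)$ as an integer combination of $\lambda_0^2$, $\lambda_0\lambda_1$ and $\lambda_1^2$. Moreover $\lambda_0+p\lambda_1=(2p+1)q^2$, so that
\[
(2p+1)^2q^4=\lambda_0^2+2p\lambda_0\lambda_1+p^2\lambda_1^2 .
\]
Thus, if $\alpha$ is a large multiple of $(2p+1)^2$, then $\alpha q^4-f(\lambda)$ is a combination of $\lambda_0^2$, $\lambda_0\lambda_1$, $\lambda_1^2$ with positive integer coefficients. Adding the corresponding modules to $N$, we obtain a maximal Cohen-Macaulay module of the form $R_0\oplus W$ with
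\[
\varphi_{R_0\oplus W}=\alpha q^d+\psi .
\]

\vspace{2mm}
\noindent{\bf Step 4}.
Let $K$ be the fraction field of $R_0$, and let $\rho$ be the rank of $R_0\oplus W$. By Eisenstein's criterion, $K'=K(x_1^{1/\rho})$ is a field of degree $\rho$ over $K$. Since $W$ is torsion-free, we can embed it in $K'$ so that $K'=K\oplus KW$. Choose a non-zero $c\in\m_0$ with $c\,W\cdot W\subset R_0\oplus W$, and put
\[
W'=c^{p+2}W,\qquad R=R_0\oplus W'\subset K' .
\]
Then $W'\cdot W'\subset c^{2p+3}(R_0\oplus W)\subset c^{p+1}R$. So $R$ is a domain, finite over $R_0$, and it is local with maximal ideal $\m=\m_0\oplus W'$. Every $w\in W'$ satisfies $w^p\in c^pR$, and therefore $\m^{[q]}=\m_0^{[q]}R$ for all $e>0$. As an $R_0$-module, $R$ is isomorphic to $R_0\oplus W$. Hence $R$ is Cohen-Macaulay and $\varphi_R=\alpha q^d+\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We work in the complete case with $k=\F_p$. We may assume that $n_1\ge1$. Put $d_0=n_1+4$ and $c=d-d_0$, and choose a positive integer $C$ with $|\psi(e)|\le Cq^c$ for all $e$. Then $\psi+Cq^c$ is a sum of $2C$ sequences of integers with values in $[0,q^c]$. Each of these has an expansion
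\[
\psi_0(e)+\psi_1(e)q+\cdots+\psi_c(e)q^c,\qquad0\le\psi_i(e)<q .
\]
By Lemma~\ref{key} and Remark~\ref{closure}, $\psi$ belongs to $\K_{n_1+c}=\K_{d-4}$. Now apply Proposition~\ref{ring}.
\end{proof}

\begin{Remark}
Since $\K_{d-4}$ contains the integer polynomials of degree at most $d-4$, we may add to $\psi$ in Theorem~\ref{main} any expression $\sum_{i\le d-4}\beta_ip^{ie}$ with $\beta_i\in\Z$.
\end{Remark}

\begin{proof}[Proof of Theorem~\ref{finite}]
Clearly (iii) implies (i).

Assume (i), and write $R=k[x_1,\ldots,x_n]_{(x)}/(f_1,\ldots,f_h)$ with polynomials $f_i$. Then $\varphi_R(e)$ is the dimension of the cokernel of
\[
(f_1,\ldots,f_h):\ \bigl(k[x]/(x_1^q,\ldots,x_n^q)\bigr)^h\longrightarrow k[x]/(x_1^q,\ldots,x_n^q).
\]
In the monomial bases, an entry of this matrix is found by subtracting two exponent vectors and looking up a coefficient of some $f_i$. This takes $O(e)$ cells. After adding zero columns, we get (ii).

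Assume (ii). Theorem~\ref{simulation}, in the algebraic case with $P=k$, shows that $\psi\in\K_N$ for all large $N$. Proposition~\ref{ring} gives (iii).
\end{proof}

\begin{Example}
Suppose that the integer $\psi(e)$ itself can be computed and written down using $O(e)$ cells. Then $|\psi(e)|\le q^l$ for some $l$. Let $A_e$ be the diagonal matrix of size $q^{l+1}$ whose first $\psi(e)+q^l$ diagonal entries are $0$ and whose other diagonal entries are $1$. This shows that $\psi$ satisfies (ii).

For instance, there is a Cohen-Macaulay local domain essentially of finite type over $\F_p$ whose Hilbert-Kunz function is $\alpha p^{de}$ plus the number of primes below $2^e$. There is another with
\[
\sum_{e>0}\varphi_R(e)z^e=\frac{\alpha p^dz}{1-p^dz}+\sum_{j\ge0}z^{2^j}.
\]
This series has the unit circle as a natural boundary, so it satisfies no linear differential equation with polynomial coefficients.
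\end{Example}

Theorem~\ref{main} leaves a bounded gap between the terms that are known to be constrained and the terms that are arbitrary.

\begin{Question}
What is the least possible value of $d_0$? Does Theorem~\ref{main} remain true if $R$ is required to be normal?
\end{Question}

\section{Proof of Lemma~\ref{key}}

We first choose coordinates on $\F_p[[x_1,\ldots,x_6]]$, each of which can be read on a short jet of a curve. For $\mathbf a=(a_1,\ldots,a_6)\in\N^6$, put $|\mathbf a|=a_1+\cdots+a_6$ and
\[
w_j(\mathbf a)=|\mathbf a|^2+1+a_j,\qquad
\nu(\mathbf a)=\sum_jw_j(\mathbf a)a_j=(|\mathbf a|^2+1)|\mathbf a|+\mathbf a\cdot\mathbf a .
\]
For $\gamma\in\F_p[[x_1,\ldots,x_6]]$, let $\theta_{\mathbf a}(\gamma)\in\F_p$ be the coefficient of $z^{\nu(\mathbf a)}$ in
\[
\gamma(z^{w_1(\mathbf a)},\ldots,z^{w_6(\mathbf a)})\in\F_p[[z]].
\]

\begin{Claim}\label{free}
The values $\theta_{\mathbf a}(\gamma)$, for $\mathbf a\in\N^6$, can be prescribed arbitrarily.
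\end{Claim}

\begin{proof}
Write $\gamma=\sum\gamma_{\mathbf b}x^{\mathbf b}$. Then $\theta_{\mathbf a}(\gamma)$ is the sum of the $\gamma_{\mathbf b}$ for which
\[
(|\mathbf a|^2+1)|\mathbf b|+\mathbf a\cdot\mathbf b=(|\mathbf a|^2+1)|\mathbf a|+\mathbf a\cdot\mathbf a .
\]
Since $\mathbf a\cdot\mathbf a\le|\mathbf a|^2$, this equation forces $|\mathbf b|\le|\mathbf a|$. Then $0\le\mathbf a\cdot\mathbf b\le|\mathbf a|^2$, and division with remainder by $|\mathbf a|^2+1$ gives $|\mathbf b|=|\mathbf a|$ and $\mathbf a\cdot\mathbf b=\mathbf a\cdot\mathbf a$. The last equality implies
\[
\mathbf b\cdot\mathbf b=\mathbf a\cdot\mathbf a+(\mathbf b-\mathbf a)\cdot(\mathbf b-\mathbf a).
\]
So $\theta_{\mathbf a}(\gamma)$ is $\gamma_{\mathbf a}$ plus a sum of coefficients $\gamma_{\mathbf b}$ with $|\mathbf b|=|\mathbf a|$ and $\mathbf b\cdot\mathbf b>\mathbf a\cdot\mathbf a$. In each total degree we can therefore solve for the coefficients of $\gamma$, in decreasing order of $\mathbf a\cdot\mathbf a$.
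\end{proof}

Next we express the vanishing of $\theta_{\mathbf a}(\gamma)$ by lengths. Put $P=\F_p[[x_1,\ldots,x_6,z]]$. For $\phi\in\F_p[z]$ of degree less than $\nu(\mathbf a)$, define
\[
Q_{\mathbf a,\phi}=P/\bigl(x_1-z^{w_1(\mathbf a)},\ \ldots,\ x_6-z^{w_6(\mathbf a)},\ z^{\nu(\mathbf a)+1},\ \gamma-\phi\bigr).
\]

\begin{Claim}\label{count}
Summing over all such $\phi$, we have
\[
\sum_\phi\ell(Q_{\mathbf a,\phi})=\frac{p^{\nu(\mathbf a)}-1}{p-1}+
\begin{cases}1&\text{if }\theta_{\mathbf a}(\gamma)=0,\\0&\text{otherwise.}\end{cases}
\]
\end{Claim}

\begin{proof}
Write $\nu=\nu(\mathbf a)$, and let $g\in\F_p[[z]]$ be the restriction of $\gamma$ to the curve. Then $Q_{\mathbf a,\phi}=\F_p[[z]]/(z^{\nu+1},g-\phi)$. Its length is the number of $j\in\{1,\ldots,\nu+1\}$ with $\phi\equiv g\pmod{z^j}$. For $j\le\nu$, exactly $p^{\nu-j}$ of the polynomials $\phi$ satisfy this congruence. For $j=\nu+1$ there is one such $\phi$ if the coefficient of $z^\nu$ in $g$ is zero, and there is none otherwise.
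\end{proof}

We now prove Lemma~\ref{key}. A sequence with $0\le\psi(e)<p^e$ is a sum of $p-1$ sequences whose digits in base $p$ are all $0$ or $1$. Since $\K_n$ is closed under addition, we may assume that
\[
\psi(e)=\sum_{i=0}^{e-1}b_{e,i}\,p^i,\qquad b_{e,i}\in\{0,1\}.
\]

To each pair $(e,i)$ with $0\le i<e$ we attach a vector $\mathbf a(e,i)\in\N^6$. Its first three coordinates are the numbers formed by the binary digits of $e$ in the positions congruent to $0$, $1$ and $2$ modulo $3$. Its last three coordinates are formed from $i$ in the same way. The map $(e,i)\mapsto\mathbf a(e,i)$ is injective, and $|\mathbf a(e,i)|=O(e^{1/3})$. Consequently
\begin{equation}\label{short}
\nu(\mathbf a(e,i))=O(e).
\end{equation}
This estimate is the reason for using six variables. By Claim~\ref{free}, there is a power series $\gamma$ with
\[
\theta_{\mathbf a(e,i)}(\gamma)=1-b_{e,i}\qquad\text{for all }0\le i<e.
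\]

Put
\[
\kappa(e)=\sum_{i=0}^{e-1}p^i\,\frac{p^{\nu(\mathbf a(e,i))}-1}{p-1}.
\]
By (\ref{short}), $\kappa(e)$ can be computed using $O(e)$ cells, and there is an integer $h$ with $\kappa(e)\le q^h$ for all $e>0$. Consider the $P$-module
\[
E_e=\F_p^{\oplus\,q^h-\kappa(e)}\oplus\bigoplus_{i=0}^{e-1}\bigoplus_\phi Q_{\mathbf a(e,i),\phi}^{\oplus\,p^i}.
\]
Claim~\ref{count} gives
\[
\ell(E_e)=q^h+\psi(e).
\]
By (\ref{short}) again, there is a constant $D\ge2$ such that the $Dq$-th powers of $x_1,\ldots,x_6,z$ kill $E_e$ for every $e>0$.

It remains to present $E_e$. Each cyclic summand is labelled by a string of $O(e)$ digits, which records $i$, $\phi$ and the number of the copy, or else the number of a copy of $\F_p$. Regard these labels as integers less than $q^l$ for a fixed large $l$, and attach the zero module $P/(1)$ to the unused integers. Every summand is then defined by at most eight relations. So $E_e$ is the cokernel of a $q^l\times q^{l+3}$ matrix $A_e$, in which the unused columns are zero.

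The entries of $A_e$ are polynomials of degree $O(e)$ in
\[
\omega=(x_1,\ldots,x_6,z,\gamma).
\]
Their coefficients are found from $e$ and the row and column indices using $O(e)$ cells. Thus, for $l$ large, the $A_e$ are computed in linear space from $\omega$. Neither $h$, nor $l$, nor the Turing machine depends on $\psi$, which enters only through the element $\gamma$. By Theorem~\ref{simulation}, there is an integer $n_1\ge h$, depending only on $p$, such that $q^h+\psi\in\K_{n_1}$. Hence $\psi\in\K_{n_1}$, and Lemma~\ref{key} is proved. \qed

\end{document}
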